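\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\caY}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Green function comparison for scalar curvature]{Green Function Comparison for Scalar Curvature in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp comparison theorem for Green functions on complete three-dimensional Riemannian manifolds with scalar curvature at least $6K$. For every $\lambda>\max(0,3K/4)$, the regular part on the diagonal of the Green function of $-\Delta+\lambda$ is at least its value in the space form of curvature $K$. Equality at a single point characterises the space form. Nothing is assumed about the topology or the ends.
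Under a Ricci curvature bound the inequality is a consequence of the Cheeger--Yau theorem. Under a scalar curvature bound, its limiting case $\lambda=3K/4$ with $K\geq0$ is the positive mass theorem. Our proof couples a pair of spinors to the Green function through weights determined by the variation of the Green function with respect to the metric. As an application we obtain sharp bounds for determinants per unit volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main result}

\subsection{Comparison of Green functions}
Let $(M,g)$ be a complete connected Riemannian three-manifold without boundary, with distance $d$, scalar curvature $R$ and heat kernel $p_t$. For $\lambda>0$ the {\it Green function}
\begin{align*}
G_\lambda(x,y)=4\pi\int_0^\infty e^{-\lambda t}p_t(x,y)\,dt
\end{align*}
solves $(-\Delta+\lambda)G_\lambda(x,\cdot)=4\pi\delta_x$. Near the diagonal
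\begin{align*}
G_\lambda(x,y)=\frac1{d(x,y)}+m_\lambda(x)+O(d(x,y)).
\end{align*}
The number $m_\lambda(x)$ is called the {\it mass}, or Robin constant, of $-\Delta+\lambda$ at $x$. By the short time expansion of the heat kernel,
\begin{align}\label{massheat}
m_\lambda(x)=4\pi\int_0^\infty\big(e^{-\lambda t}p_t(x,x)-(4\pi t)^{-3/2}\big)\,dt .
\end{align}
Thus it is a renormalised amount of time spent at its starting point by Brownian motion killed at rate $\lambda$. In the simply connected space form $M_K$ of curvature $K$ it equals
\begin{align*}
m^K_\lambda=\begin{cases}-k,&K\leq0,\\ -k\coth(\pi k/\sqrt K),&K>0,\end{cases}\qquad k=\sqrt{\lambda-K},
\end{align*}
where the second expression is read as an analytic function of $k^2$.

If $\operatorname{Ric}\geq2Kg$, the theorem of Cheeger and Yau \cite{CY} bounds $p_t$ from below by the heat kernel of $M_K$. The same then holds for $G_\lambda$, and
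\begin{align}\label{main}
m_\lambda(x)\geq m_\lambda^K.
\end{align}
In the other direction, \eqref{massheat} gives $m_\lambda(x)=-\sqrt\lambda+R(x)/(12\sqrt\lambda)+O(\lambda^{-3/2})$, so \eqref{main} for large $\lambda$ forces $R(x)\geq6K$.

\subsection{Scalar curvature and positive mass theorems}
A basic problem in the study of scalar curvature is to decide what remains of the Ricci comparison theorems when one assumes only $R\geq6K$, see \cite{Gro,MW,WZ}. Most of the Cheeger--Yau theorem is lost. Consider the universal cover of $(\Sp^1\times\Sp^2)\#(\Sp^1\times\Sp^2)$ with a metric of positive scalar curvature. It has a spectral gap \cite{Bro}, so the heat kernel comparison with $\R^3$ fails even on the diagonal. It also has exponential volume growth, while $\int G_\lambda(x,\cdot)\leq4\pi/\lambda$, so the comparison of Green functions fails off the diagonal for small $\lambda$. The question addressed here is whether \eqref{main} survives.

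For one value of $\lambda$ the answer is classical. If $M$ is closed, $K>0$ and $\lambda=3K/4$, then $m^K_\lambda=0$ and the metric $G_\lambda(x,\cdot)^4g$ is asymptotically flat with nonnegative scalar curvature. In this case \eqref{main} is the positive mass theorem \cite{SY,Wit,LP}. The case $K=\lambda=0$ corresponds in the same way to the positive mass theorem with arbitrary ends, see \cite{CZ}. For $\lambda>3K/4$ this reduction is not available, since $G_\lambda^4g$ has negative scalar curvature already on $M_K$.

Sharp inequalities for Green functions have also been obtained from the Gauss--Bonnet theorem on their level sets. This was done for $K=\lambda=0$ by Munteanu and Wang \cite{MW} and by Agostiniani, Mazzieri and Oronzio \cite{AMO}. The case $K<0$, $\lambda=0$ was treated on asymptotically hyperbolic manifolds in \cite{KOP}, and the case $K>0$, $\lambda=3K/4$ by Manea \cite{Man}. These arguments need topological control of the level sets, and it is shown in \cite{Man} that in the last case no assumption on the topology of $M$ makes them connected. All these results concern $\lambda=\max(0,3K/4)$. We are not aware of an earlier sharp result for larger $\lambda$.

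\subsection{Main result}
We answer the question positively for all larger $\lambda$. The following statement combines Propositions \ref{massprop}, \ref{rigidity} and \ref{range}.

\begin{theorem}\label{mainthm}
Let $K\in\R$ and let $(M,g)$ be a complete connected Riemannian three-manifold with $R\geq6K$. Then
\begin{align*}
m_\lambda(x)\geq m^K_\lambda\qquad\text{for all }x\in M\text{ and all }\lambda>\max(0,3K/4).
\end{align*}
Equality holds for one such pair $(x,\lambda)$ if and only if $(M,g)$ is isometric to $M_K$. For $K>0$ the inequality also holds at $\lambda=3K/4$, and for every $\lambda\in(0,3K/4)$ it fails on the round cylinder with $R=6K$.
\end{theorem}

In particular, in dimension three the bound $R\geq6K$ is equivalent to the family of inequalities \eqref{main} in this range of $\lambda$. Integration in $x$ and $\lambda$ gives bounds for zeta-regularised determinants. We write $\caL_g=-\Delta+R/8$ for the conformal Laplacian and $\caY(M,[g])$ for the Yamabe constant.

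\begin{corollary}\label{detcor}
Let $(M,g)$ be a closed connected Riemannian three-manifold.

(a) If $R\equiv6K\leq0$ and $\lambda>0$, then
$\log\det(-\Delta+\lambda)<-\tfrac1{6\pi}(\lambda-K)^{3/2}\Vol(M)$.

(b) If $R\equiv6K>0$ and $\lambda\geq3K/4$, then $\log\det(-\Delta+\lambda)/\Vol(M)$ is at most its value on $M_K$, with equality only for $M_K$.

(c) If $\caY(M,[g])>0$, then
\begin{align*}
\log\det\caL_g\leq\Big(\frac{\caY(M,[g])}{\caY(\Sp^3)}\Big)^{3/2}\log\det\caL_{\Sp^3},
\end{align*}
with equality only if $(M,g)$ is conformal to the round sphere.
\end{corollary}

Here $\log\det\caL_{\Sp^3}=\frac14\log2-\frac{3\zeta(3)}{8\pi^2}>0$, see e.g.\ \cite{KPS}. The behaviour of $\det\caL_g$ near the round metric, which is a local maximum, was determined by Okikiolu \cite{Oki}, see also \cite{MO}.

Our proof uses spinors, following Witten \cite{Wit}, and several of its ingredients have precedents. Weighted versions of the Lichnerowicz formula go back to Hijazi \cite{Hij}. The use of a spinor with a pole to estimate the mass of the conformal Laplacian is due to Ammann and Humbert \cite{AH}, see also \cite{HH}. Pairs of spinors coupled by a potential which depends on an auxiliary function are used by Cecchini and Zeidler \cite{CZ}. What is new is a choice of weights and couplings, as functions of $G_\lambda$, for which the resulting inequality is sharp although the equation is not conformally covariant.

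Section \ref{model} constructs the weights and proves their positivity, which is delicate only on the sphere. Section \ref{comparison} proves Theorem \ref{mainthm} and Section \ref{dets} proves Corollary \ref{detcor}. Section \ref{prospects} lists some remaining questions. Our conventions on spinors and the standard facts we use are in the Appendix.

\section{The model spaces}\label{model}

By scaling we assume $K\in\{-1,0,1\}$, and we fix $\lambda>\max(0,3K/4)$. This section deals with functions of one variable $\rho\in(0,\rho_*)$, where $\rho_*=\pi$ if $K=1$ and $\rho_*=\infty$ otherwise. A prime denotes $d/d\rho$.

\subsection{Green function}
Let $S$ be $\sinh\rho$, $\rho$ or $\sin\rho$ for $K=-1,0,1$. Put $C=S'$ and
\begin{align*}
\sigma_1=\frac{C-1}{2S},\qquad\sigma_2=\frac{C+1}{2S}.
\end{align*}
From $C^2+KS^2=1$ we get
\begin{align}\label{sigma}
\sigma_1\sigma_2=-\tfrac K4,\qquad\sigma_i'=-\sigma_i^2-\tfrac K4,\qquad\sigma_1'=\frac{\sigma_1}S,\qquad\sigma_2'=-\frac{\sigma_2}S.
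\end{align}
The Green function of $M_K$ at distance $\rho$ is
\begin{align*}
U=\frac{e^{-k\rho}}{S}\quad(K\leq0),\qquad U=\frac{\sinh k(\pi-\rho)}{S\sinh k\pi}\quad(K=1).
\end{align*}
It satisfies $(S^2U')'=\lambda S^2U$ and $U'<0$, and it decreases from $\infty$ to a limit $U_*$. This limit is zero for $K\leq0$ and positive for $K=1$. We set
\begin{align*}
\ell=-\log U,\qquad p=\ell'>0,\qquad W=U^2-U_*^2.
\end{align*}
The function $v=SU$ satisfies $v''=k^2v$ and $v'^2-k^2v^2=U_*^2$. These give
\begin{align}\label{riccati}
p'=p^2-\lambda-\frac{2Cp}S,\qquad W=-S^2p'U^2,\qquad(S^2W)''=4S^2(\lambda U^2-KW).
\end{align}

\subsection{Variation of the metric and the weights}
For $K=1$ we put
\begin{align*}
\gamma=\frac{4\lambda}3>1,\qquad\eta_*=\frac{2\gamma+3}{5\gamma}\in(0,1).
\end{align*}
Let $\delta_*=U_*^2/\eta_*$ if $K=1$ and $\delta_*=0$ otherwise. Define
\begin{gather*}
\delta=\delta_*+2\int_\rho^{\rho_*}\frac WS,\qquad\kappa=-W'-\frac{2CW}S-KS\delta,\\
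w_1=W-\frac{1+C}2\,\delta,\qquad w_2=W+\frac{1-C}2\,\delta=w_1+\delta.
\end{gather*}

The origin of these formulas is the following observation, which the proofs do not use. If the metric of $M_K$ is varied by $\dot g$, compactly supported away from the pole, the mass varies by $\frac1{4\pi}\int\langle T,\dot g\rangle$. Here $T=dU\otimes dU-\frac12(|dU|^2+\lambda U^2)g$ is the stress-energy tensor of $U$. The sum $w=w_1+w_2$ solves $\nabla^2w-(\Delta w+2Kw)g=8T$, whose left-hand side is the adjoint of the linearised scalar curvature. Hence the mass varies by $\frac1{32\pi}\int w\dot R$. To go beyond first order we shall divide the weight $w$ between two spinors.

Differentiation gives
\begin{align}\label{wode}
w_i'=-\kappa-2\sigma_iw_i.
\end{align}
The functions $h_i:=2\sigma_iw_i+\kappa/2$ do not involve $\delta$:
\begin{align}\label{h}
h_1=pU^2-\frac WS,\qquad h_2=pU^2+\frac WS.
\end{align}
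Since $S^2\kappa=-(S^2W)'-KS^3\delta$, the last identity in \eqref{riccati} yields
\begin{align}\label{kode}
\kappa'+\frac{2C}S\kappa=3K(w_1+w_2)-4\lambda U^2.
\end{align}
Wherever $w_1,w_2,\kappa$ are positive we define, with $\partial_\ell=p^{-1}d/d\rho$,
\begin{gather}
\eta_i=\frac{h_i}{pw_i},\qquad\theta=\frac\kappa{\sqrt{w_1w_2}},\nonumber\\
\begin{gathered}
P_i=\partial_\ell\eta_i+\eta_i-\tfrac12\eta_i^2,\qquad N_i=\tfrac38\theta^2+\tfrac32K-\lambda\eta_i,\\
L=\partial_\ell\theta+\tfrac12\theta(\eta_1+\eta_2).
\end{gathered}\label{PNL}
\end{gather}

\begin{lemma}\label{squares}
We have
\begin{align*}
p^2w_1P_1=w_2N_2,\qquad p^2w_2P_2=w_1N_1,\qquad p\sqrt{w_1w_2}\,L=2(w_1N_1+w_2N_2).
\end{align*}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the quantity \eqref{kode}. By \eqref{h}, $w_1\eta_1+w_2\eta_2=2U^2$, so $\Gamma=\sum_iw_i(3K-2\lambda\eta_i)$. Put $z_i=\kappa/(2w_i)$. Then $p\eta_i=2\sigma_i+z_i$, and \eqref{wode} gives
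\begin{align*}
z_i'+\frac{2C}Sz_i=\frac\Gamma{2w_i}+2z_i^2+2\sigma_iz_i.
\end{align*}
Using \eqref{sigma} and \eqref{riccati} we obtain
\begin{align*}
p^2P_i=(p\eta_i)'+\frac{2C}Sp\eta_i-\tfrac12(p\eta_i)^2+\lambda\eta_i=\tfrac32z_i^2+\frac\Gamma{2w_i}-\tfrac32K+\lambda\eta_i.
\end{align*}
Multiplying by $w_i$ gives the first two identities. Finally $\theta'/\theta=\kappa'/\kappa+\sum_i(z_i+\sigma_i)$, so
\begin{align*}
p\sqrt{w_1w_2}\,L=\Gamma+\tfrac32\kappa(z_1+z_2)=\Gamma+\tfrac34\theta^2(w_1+w_2),
\end{align*}
which is the third.
\end{proof}

The main input for Section \ref{comparison} is the following positivity statement. It is proved in the next two subsections.

\begin{proposition}\label{positivity}
The functions $w_i,\kappa,\eta_i,N_i$ are positive on $(0,\rho_*)$. If $K=1$, then $\eta_1,\eta_2,\theta$ are smooth functions of $\ell$ up to $\ell_*=-\log U_*$. At $\ell_*$ they take the values $\eta_*$, $2\eta_*$ and $\theta_*=\sqrt{8(\gamma-1)/5}$.
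\end{proposition}

We also record the behaviour as $\rho\to0$. Let $m_0=-m^K_\lambda$, which is positive because $\lambda>\max(0,3K/4)$. The function $S^2W=1-2m_0\rho+O(\rho^2)$ is smooth at $0$ and $\delta=O(\rho^{-2})$. Hence the definitions and \eqref{wode} give
\begin{align}\label{pole}
\kappa\sim\frac{2m_0}{\rho^2},\qquad w_1\sim\frac{2m_0}\rho,\qquad w_2\sim\frac1{\rho^2},\qquad\eta_1\to\tfrac12,\qquad\eta_2\to2.
\end{align}

\subsection{Flat and hyperbolic space}
Let $K\leq0$. Then $W=U^2$, $p=k+C/S$ and $C\geq1$. We claim that
\begin{align}\label{deltabound}
\frac{U^2}{2kS+C}\leq\delta<\frac{U^2}C.
\end{align}
All three functions vanish at infinity, so it suffices to compare their derivatives with $\delta'=-2U^2/S$. For the first inequality this comparison reduces to $-K\leq4k^2$, and for the second to $2k-KS/C>0$. Both conditions hold.

It follows that $0<w_1<w_2\leq U^2$. Also $\kappa=2kU^2-KS\delta>0$, and $h_i>0$ by \eqref{h}. In the following combination the terms quadratic in $\delta$ cancel:
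\begin{align*}
\tfrac38\kappa^2+\tfrac32Kw_1w_2=\tfrac32\lambda U^4-\tfrac32K(kS+C)U^2\delta\geq\tfrac32\lambda U^4.
\end{align*}
We obtain $w_1w_2N_1$ and $w_1w_2N_2$ by subtracting $\lambda h_1w_2/p$ and $\lambda h_2w_1/p$ from the left-hand side. Clearly $h_1w_2/p<U^4$. With $z=1/(kS+C)$ we have $h_2/p=(1+z)U^2$, and \eqref{deltabound} gives $w_1\leq U^2-\delta\leq(1-z/2)U^2$. Hence $h_2w_1/p\leq\frac98U^4$. Thus $N_1,N_2>0$, which proves Proposition \ref{positivity} for $K\leq0$.

\subsection{The sphere}
Let $K=1$. We integrate from the antipode towards the pole. In this subsection we use the variables
\begin{align*}
x=\frac{1+C}2=S\sigma_2,\qquad y=1-x,\qquad\omega=\frac yx,
\end{align*}
and a dot denotes $-\sigma_2^{-1}d/d\rho=2y\,d/dx$. Define
\begin{align*}
q=\frac p{\sigma_2},\qquad j=\frac{h_1}{pU^2},\qquad J=\frac jx,\qquad H=q-1-J.
\end{align*}
By \eqref{h} we have $W=xq(1-j)U^2$, and so
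\begin{align}\label{jbound}
0<xq(1-j)<1\qquad(0<x<1).
\end{align}
By \eqref{riccati}, $1-j=-Sp'/p=\lambda S/p+2C-Sp$. These two equalities can be written as
\begin{align}\label{qode}
\dot q=-qJ,\qquad xH=3y\Big(\frac\gamma q-1\Big).
\end{align}
The function $U$ is analytic in $x\in[0,1)$. Hence so are $q=-\dot\ell$, $J$ and $H$, and $q(0)=\gamma$. Differentiating the second equation in \eqref{qode} gives
\begin{align}\label{Hode}
x\dot H=-(2-j)H+3yJ.
\end{align}
At $x=0$ this reads $2H=3J$, so that $J(0)=\frac25(\gamma-1)>0$.

\smallskip
\noindent{\it Step 1. The functions $J,H,w_i,\kappa,\eta_i$ are positive.}
Suppose that $J$ has a first zero. There $q<\gamma$, so $H>0$ by \eqref{qode}. Then \eqref{Hode} gives $\dot J=-\dot H=2H/x>0$, which is impossible. Hence $J>0$, and then $H>0$, on $[0,1)$. In particular $h_1>0$.

The function $w_1/x=q(1-j)U^2-\delta$ is analytic on $[0,1)$ and equals $U_*^2(\gamma-1/\eta_*)>0$ at $x=0$. By \eqref{wode} its dot derivative is $2qJU^2>0$. So $w_2>w_1>0$ on $(0,1)$. Moreover $\kappa=2h_1-4\sigma_1w_1>0$ and $\eta_i>0$.

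\smallskip
\noindent{\it Step 2. Reduction to an inequality.}
Put
\begin{align*}
f=q+\frac{\dot J}J,\qquad n=q\eta_1=\frac{qJU^2}{w_1/x}.
\end{align*}
Both are analytic on $[0,1)$, and $\dot H=-Jf$. Equation \eqref{Hode} becomes
\begin{align}\label{relation}
(2-j)H=j(f+3\omega),
\end{align}
or equivalently $j(f+H-3)=2H-3J$. We differentiate the latter form, using $(\log j)\dot{}=f-q+2\omega$, and we differentiate $\log n$. The result is
\begin{align}
\dot f&=\omega(8+q+2J-7f)+qH+f(2J-1-f),\label{fode}\\
\dot n&=n(f+q-J-2n).\label{node}
\end{align}
Since $\dot f$ is finite at $x=0$, we have $7f=8+q+2J$ there. Thus
\begin{align*}
f(0)=\frac{9\gamma+36}{35},\qquad n(0)=\frac{2\gamma+3}5.
\end{align*}
From \eqref{node} and $\dot\ell=-q$ we get $P_1=\eta_1(3n-2f)/(2q)$. By Lemma \ref{squares}, $N_2>0$ is therefore equivalent to $3n>2f$.

\smallskip
\noindent{\it Step 3. Three lower bounds.}
We claim that on $(0,1)$
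\begin{align}\label{lower}
f>y,\qquad5n\geq2q+3y,\qquad n>qj.
\end{align}
The first holds at $x=0$. At a first point where $f=y$, equation \eqref{fode} would give
\begin{align*}
\dot f-\dot y=\omega(8+q+2J-7y)+qH+y(2J+1-y)>0,
\end{align*}
which is impossible. For the second, the function $\Phi=5n-2q-3y$ vanishes at $x=0$. At any zero of $\Phi$, including this one, the bounds $f\geq y$ and $J\leq q-1$ give
\begin{align*}
\dot\Phi=(2q+3y)\Big(f+\frac{q-6y}5\Big)+3y(2-J)\geq\frac{2q^2-14qy+42y^2}5>0.
\end{align*}
Hence $\Phi\geq0$. The third follows from $w_1<W<U^2$.

\smallskip
\noindent{\it Step 4. Positivity of $N_2$.}
At $x=0$ we have $3n-2f=(24\gamma-9)/35>0$. Suppose that $3n-2f$ has a first zero. By \eqref{fode} and \eqref{node}, at this point $\frac32\dot n-\dot f=\Psi(f)$, where
\begin{align*}
\Psi(s)=\tfrac23s^2+H(s-q)+2s\,\frac{1-j}x+\omega(5s-8-q-2J).
\end{align*}
We reach a contradiction by showing that $\Psi(f)>0$. Note that $\Psi$ is increasing for $s>0$.

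Assume first that $j\leq\frac12$. Then $J\leq\frac1{2x}$, and $q\leq\frac2x$ by \eqref{jbound}. By \eqref{lower}, $f=\frac32n\geq f_0:=\frac35(J+H)+b$, where $b=(15-9x)/10$. Expanding,
\begin{align*}
\Psi(f_0)&=\Big[\frac23b^2+\frac3{2x}+\frac{9x}2-\frac{24}5\Big]+J\Big[\frac6{5x}+\frac{27x}{25}-\frac95-\frac{24J}{25}\Big]\\
&\quad+H\Big[\frac{16}{5x}-\frac3{10}-\frac{81x}{50}-\frac{4(q-1)+24J}{25}\Big].
\end{align*}
The first term is at least $3\sqrt3-\frac{24}5>\frac13$. The second is concave in $J$ and vanishes at $J=0$. At $J=\frac1{2x}$ it equals $(\frac3{5x}-\frac34)^2-\frac9{400}$, so it is at least $-\frac9{400}$. The last bracket is at least $\frac{12}{5x}-\frac{48}{25}>0$. Hence $\Psi(f)>0$.

Assume next that $j>\frac12$. Then $f>\frac34q$ by \eqref{lower}, and \eqref{relation} gives $H\geq\frac13(f+3\omega)\geq\frac14q+\omega$. Consequently
\begin{align*}
\tfrac12(1+\omega)\leq J\leq\tfrac34q-1-\omega,
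\end{align*}
which implies $q\geq2(1+\omega)$. Using these bounds and $H\leq q$, we get
\begin{align*}
\Psi(f)\geq\Psi(\tfrac34q)\geq\tfrac18q^2+\omega\big(\tfrac54q-6+2\omega\big)\geq\tfrac12(1-5\omega+10\omega^2)>0.
\end{align*}
This proves $N_2>0$.

\smallskip
\noindent{\it Step 5. The endpoint and the positivity of $N_1$.}
The functions $\eta_1=n/q$ and $\eta_2=(2-j)U^2/w_2$ are analytic at $x=0$, with values $\eta_*$ and $2\eta_*$. The function $N_2=p^2w_1P_1/w_2$ is analytic and vanishes there. Hence $\theta^2=\frac83(N_2+\lambda\eta_2-\frac32)$ is analytic with value $\frac85(\gamma-1)>0$. Since $\dot\ell=-q\neq0$, we may replace $x$ by $\ell$ as a variable near the endpoint.

We claim that $\eta_2>\eta_1$. This holds at $\ell_*$. At a point where $\eta_1=\eta_2$ we have $N_1=N_2>0$, so Lemma \ref{squares} gives
\begin{align*}
p^2\partial_\ell(\eta_2-\eta_1)=p^2(P_2-P_1)=N_2\Big(\frac{w_1}{w_2}-\frac{w_2}{w_1}\Big)<0.
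\end{align*}
This is impossible at the largest such value of $\ell$, and the claim follows. Thus $N_1=N_2+\lambda(\eta_2-\eta_1)>0$, and the proof of Proposition \ref{positivity} is complete.

\section{Comparison of the masses}\label{comparison}

Let $(M,g)$ be as in Theorem \ref{mainthm}. Fix $o\in M$ and write $r=d(o,\cdot)$ and $G=G_\lambda(o,\cdot)$. If $M$ is not orientable, $G$ lifts to the sum of two Green functions of the orientation cover, so $m_\lambda(o)$ is strictly larger than the mass of the cover. We may therefore assume that $M$ is orientable. Being three-dimensional it is then spin, and we fix a spin structure.

\subsection{A divergence inequality}
For $\eps\in(0,1)$ we put
\begin{align*}
u=G+\eps,\qquad\ell=-\log u.
\end{align*}
Since $0\leq\Delta u\leq\lambda u$ on $M\setminus\{o\}$, we have there
\begin{align}\label{ellineq}
\Delta\ell\geq|\nabla\ell|^2-\lambda.
\end{align}
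Outside any ball around $o$ the function $G$ is bounded, since it agrees there with the resolvent applied to a test function. The purpose of $\eps$ is to make $\ell$ bounded there as well.

On $\Omega=\{u>U_*\}\subset M\setminus\{o\}$ we define $\rho$ by $U(\rho)=u$. All functions of Section \ref{model} then become functions on $\Omega$, and $\nabla\ell=p\nabla\rho$. If $K\leq0$, then $\Omega=M\setminus\{o\}$. If $K=1$, we extend $\eta_1,\eta_2,\theta$ to $\ell\geq\ell_*$ by their values at $\ell_*$. In all cases they become positive, continuous and piecewise smooth functions of $\ell\in\R$, and we define $P_i,N_i,L$ by \eqref{PNL}.

For spinors $\phi_1,\phi_2\in H^2_{\rm loc}(M\setminus\{o\})$ consider the vector field
\begin{align*}
X=\sum_{i=1}^2\big(Y(\phi_i)+\eta_i|\phi_i|^2\nabla\ell\big)-\theta Z(\phi_1,\phi_2),
\end{align*}
with $Y$ and $Z$ as in \eqref{YZ}. Put $\caT_i=(\nabla\phi_i+\eta_i\,d\ell\otimes\phi_i)^\circ$ and
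\begin{align*}
\caD_1=D\phi_1-\tfrac12\eta_1\nabla\ell\cdot\phi_1+\tfrac34\theta\phi_2,\qquad
\caD_2=D\phi_2-\tfrac12\eta_2\nabla\ell\cdot\phi_2-\tfrac34\theta\phi_1.
\end{align*}

\begin{lemma}\label{divlemma}
Almost everywhere
\begin{align*}
\dv X\geq\sum_{i=1}^2\big(|\caT_i|^2-\tfrac23|\caD_i|^2\big)+\caQ,
\end{align*}
where $\caQ\geq0$. On $\Omega$, writing $\phi_1=\sqrt{w_1}\,\alpha$ and $\phi_2=\sqrt{w_2}\,\beta$, we have
\begin{gather*}
\caQ=w_2N_2|E_1|^2+w_1N_1|E_2|^2,\\
E_1:=\beta-\nabla\rho\cdot\alpha,\qquad E_2:=\alpha+\nabla\rho\cdot\beta.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\tilde D_i=D\phi_i-\frac12\eta_i\nabla\ell\cdot\phi_i$. We apply Lemma \ref{weighted} with $V=\eta_i\nabla\ell$. By \eqref{ellineq} and $R\geq6K$,
\begin{align*}
\dv\big(Y(\phi_i)+\eta_i|\phi_i|^2\nabla\ell\big)\geq|\caT_i|^2-\tfrac23|\tilde D_i|^2+\big(P_i|\nabla\ell|^2+\tfrac32K-\lambda\eta_i\big)|\phi_i|^2.
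\end{align*}
By \eqref{divYZ},
\begin{align*}
-\dv(\theta Z)=-\theta\langle\tilde D_1,\phi_2\rangle+\theta\langle\phi_1,\tilde D_2\rangle-L\langle\nabla\ell\cdot\phi_1,\phi_2\rangle.
\end{align*}
Completing the squares in $\tilde D_i$ gives the inequality with
\begin{align*}
\caQ=\sum_i\big(P_i|\nabla\ell|^2+N_i\big)|\phi_i|^2-L\langle\nabla\ell\cdot\phi_1,\phi_2\rangle.
\end{align*}
On $\Omega$ the stated formula for $\caQ$ is Lemma \ref{squares}, and $\caQ\geq0$ by Proposition \ref{positivity}.

It remains to treat $K=1$ and $\ell\geq\ell_*$. For $\ell>\ell_*$ we have
\begin{align*}
P_1>0,\quad N_2=0,\quad P_2=2\eta_*(1-\eta_*),\quad N_1=\lambda\eta_*,\quad L=\tfrac32\theta_*\eta_*.
\end{align*}
Hence $L^2=\frac{18}5(\gamma-1)\eta_*^2=4P_2N_1$, and so $\caQ\geq0$. This is the reason for our choice of $\delta_*$. On $\{\ell=\ell_*\}$ we have $\nabla\ell=0$ almost everywhere, so $\caQ=N_1|\phi_1|^2\geq0$ there.
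\end{proof}

\subsection{Dirac equation}
We would like to solve $\caD_1=\caD_2=0$. It is convenient to modify this system near $o$, so that its singular solutions are the familiar ones. Fix $\Lambda>0$ with $2\Lambda^2>\lambda+3$ and put
\begin{align*}
A_1=\frac{e^{-\Lambda\rho}(\Lambda+\sigma_1)}{\Lambda S},\qquad A_2=\frac{e^{-\Lambda\rho}(\Lambda+\sigma_2)}S.
\end{align*}
By \eqref{sigma} we have $A_1'+2\sigma_1A_1=-A_2$ and $A_2'+2\sigma_2A_2=-\Lambda^2A_1$. The functions
\begin{align}\label{Aexp}
\rho A_1=1+O(\rho),\qquad\rho^2A_2=1+O(\rho^2)
\end{align}
are smooth at $\rho=0$.

Let $\tau_i^*=3\kappa/(4w_i)$. For functions $\tau_i(\rho)$ define
\begin{align*}
Q_1&=w_2N_2-\tfrac23w_1(\tau_1-\tau_1^*)^2=\kappa\tau_1-\tfrac23w_1\tau_1^2-w_2(\lambda\eta_2-\tfrac32K),\\
Q_2&=w_1N_1-\tfrac23w_2(\tau_2-\tau_2^*)^2=\kappa\tau_2-\tfrac23w_2\tau_2^2-w_1(\lambda\eta_1-\tfrac32K).
\end{align*}
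For the choice $\tau_1=A_2/A_1$, $\tau_2=\Lambda^2A_1/A_2$, the asymptotics \eqref{pole} give
\begin{align*}
Q_1\sim\tfrac23m_0\rho^{-3},\qquad Q_2\sim m_0(2\Lambda^2-\lambda+3K)\rho^{-1}.
\end{align*}
So $\tau_i$ and $Q_i$ are positive on some interval $(0,2\rho_0]$ with $2\rho_0<\rho_*$. We make this choice on $(0,\rho_0]$, take $\tau_i=\tau_i^*$ for $\rho\geq2\rho_0$, and use a smooth convex combination in between. Then $\tau_i>0$ and $Q_i>0$ on $(0,\rho_*)$.

The system we solve is
\begin{align}\label{system}
D\phi_1=b_1\nabla\ell\cdot\phi_1-c_1\phi_2,\qquad D\phi_2=b_2\nabla\ell\cdot\phi_2+c_2\phi_1,
\end{align}
where
\begin{align*}
b_i=\tfrac12\eta_i+\frac{\tau_i-\tau_i^*}p,\qquad c_1=\tau_1\sqrt{w_1/w_2},\qquad c_2=\tau_2\sqrt{w_2/w_1}.
\end{align*}
For $\rho\geq2\rho_0$ these are $b_i=\frac12\eta_i$ and $c_i=\frac34\theta$, and we use the same formulas for $\ell\geq\ell_*$. For a solution of \eqref{system} we have
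\begin{align*}
\caD_1=-\sqrt{w_1}(\tau_1-\tau_1^*)E_1,\qquad\caD_2=\sqrt{w_2}(\tau_2-\tau_2^*)E_2
\end{align*}
on $\Omega$, and $\caD_i=0$ elsewhere. Hence Lemma \ref{divlemma} gives
\begin{align}\label{divX}
\dv X\geq|\caT_1|^2+|\caT_2|^2+\mathbf 1_\Omega\big(Q_1|E_1|^2+Q_2|E_2|^2\big).
\end{align}

We remove the gradient terms in \eqref{system} by setting $\psi_i=F_i(\ell)\phi_i$, where $F_i>0$ and $\partial_\ell F_i=-b_iF_i$. By \eqref{wode}, $(\log F_i\sqrt{w_i})'=-\tau_i-2\sigma_i$. So we can normalise $F_i$ by requiring $F_i\sqrt{w_i}=A_i$ for $\rho\leq\rho_0$. The system becomes
\begin{align}\label{system2}
D\psi_1=-a_1\psi_2,\qquad D\psi_2=a_2\psi_1,
\end{align}
with $a_1=c_1F_1/F_2$ and $a_2=c_2F_2/F_1$. On a small ball $B$ around $o$, which can be chosen independent of $\eps$, we have $\rho\leq\rho_0$. There
\begin{align*}
a_1=1,\qquad a_2=\Lambda^2,\qquad\alpha=\psi_1/A_1,\qquad\beta=\psi_2/A_2.
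\end{align*}
Since $\ell$ is bounded outside $B$, the functions $a_i$ are bounded above and below by positive constants on all of $M$. They are also locally Lipschitz.

\begin{proposition}\label{existence}
Let $\psi_0$ be a unit spinor at $o$. There is a solution $\psi_1,\psi_2\in H^2_{\rm loc}(M\setminus\{o\})$ of \eqref{system2} such that
\begin{align}\label{source}
(D^2+\Lambda^2)\psi_1=4\pi\psi_0\delta_o\quad\text{in }B
\end{align}
and such that $X$ is integrable on $M\setminus B$.
\end{proposition}

\begin{proof}
Cutting off a local fundamental solution, we get a spinor $\psi^s$ supported in $B$ with $(D^2+\Lambda^2)\psi^s=4\pi\psi_0\delta_o+\chi$, where $\chi$ is smooth. Let $\mathcal H$ be the space of spinors $\xi\in L^2$ with $D\xi\in L^2$. By the Lax--Milgram lemma there is $\xi\in\mathcal H$ with
\begin{align*}
\int a_1^{-1}\langle D\xi,D\xi'\rangle+a_2\langle\xi,\xi'\rangle=-\int\langle\chi,\xi'\rangle\qquad\text{for all }\xi'\in\mathcal H.
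\end{align*}
Then $\psi_1=\psi^s+\xi$ and $\psi_2=-a_1^{-1}D\psi_1$ satisfy \eqref{source}, and they satisfy \eqref{system2} on $M\setminus\{o\}$. Elliptic regularity gives $\psi_i\in H^2_{\rm loc}$ there. As $F_i$ is $C^{1,1}$, the same holds for $\phi_i$.

Away from $o$ the spinors $\psi_i$ and $D\psi_i$ are square integrable. By \eqref{H1} so is $\nabla\psi_i$. Since $u$ is positive and subharmonic, integration by parts gives $\|\zeta\nabla u\|_2\leq2\|u\nabla\zeta\|_2$ for test functions $\zeta$ on $M\setminus\{o\}$. As $u$ is bounded away from $o$ and $M$ is complete, this extends to $H^1$ functions vanishing near $o$. Applied to a cutoff of $|\psi_i|$, it shows that $|\psi_i||\nabla\ell|\in L^2(M\setminus B)$. All the coefficients are bounded on $M\setminus B$, so $X$ is integrable there.
\end{proof}

\subsection{The flux at the pole}

\begin{proposition}\label{massprop}
Let $\mu=m_\lambda(o)-m^K_\lambda+\eps$. The solution of Proposition \ref{existence} satisfies
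\begin{align}\label{massineq}
\int_M\big(|\caT_1|^2+|\caT_2|^2\big)+\int_\Omega\big(Q_1|E_1|^2+Q_2|E_2|^2\big)\leq8\pi\mu.
\end{align}
In particular $m_\lambda(o)\geq m^K_\lambda$.
\end{proposition}

\begin{proof}
Let $\nu=\nabla r$. The field $X$ is integrable at infinity and $\dv X\geq0$. By completeness there are compactly supported cutoffs increasing to $1$ whose gradients tend uniformly to $0$. Hence for small $s>0$
\begin{align}\label{stokes}
\int_{\{r>s\}}\dv X=-\int_{\{r=s\}}\langle X,\nu\rangle.
\end{align}
We compute the limit of the right-hand side, using the notation $O_j$ from the Appendix.

By \eqref{hadamard}, $1/u=r-(m_\lambda(o)+\eps)r^2+O_1(r^3)$. On the other hand $1/U=\rho-m_\lambda^K\rho^2+O(\rho^3)$ is smooth at $\rho=0$. Therefore
\begin{align}\label{rhoexp}
\rho=r-\mu r^2+O_1(r^3).
\end{align}
Extend $\psi_0$ by radial parallel transport, so that $\nabla\psi_0=O(r)$. By \eqref{source} and \eqref{hadamard},
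\begin{align*}
\psi_1=r^{-1}\psi_0+O_1(1),\qquad\psi_2=-D\psi_1=r^{-2}\nu\cdot\psi_0+O_1(1).
\end{align*}
Together with \eqref{Aexp} and \eqref{rhoexp} this gives
\begin{align*}
\alpha=\psi_0+O_1(r),\qquad\beta=(1-2\mu r)\,\nu\cdot\psi_0+O_1(r^2).
\end{align*}
Now $Y(\phi_1)=w_1Y(\alpha)=O(r^{-1})$ and $Y(\phi_2)=w_2Y(\beta)$. Let $e_1,e_2$ be orthonormal and orthogonal to $\nu$. Since $\nabla_{e_a}\nu=e_a/r+O(r)$,
\begin{align*}
\langle Y(\beta),\nu\rangle=\sum_{a=1,2}\langle\nu\cdot e_a\cdot\nabla_{e_a}\beta,\beta\rangle=-\frac2r|\beta|^2+O(r).
\end{align*}
Next, $\eta_iw_i\nabla\ell=h_i\nabla\rho$ with $h_i=2\sigma_iw_i+\kappa/2$, and $\sigma_1w_1=O(1)$. Collecting terms,
\begin{align*}
\langle X,\nu\rangle&=w_2|\beta|^2\Big(2\sigma_2\partial_r\rho-\frac2r\Big)\\
&\quad+\kappa\Big(\frac{|\alpha|^2+|\beta|^2}2\,\partial_r\rho-\langle\nu\cdot\alpha,\beta\rangle\Big)+O(r^{-1}).
\end{align*}
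The second bracket is $O(r)$. Since $\sigma_2=\rho^{-1}+O(\rho)$, the first is $-2\mu+O(r)$ by \eqref{rhoexp}. Using \eqref{pole} we conclude that $r^2\langle X,\nu\rangle\to-2\mu$ uniformly. Thus \eqref{stokes} tends to $8\pi\mu$, and \eqref{divX} gives \eqref{massineq}. In particular $\mu\geq0$, and the last claim follows by letting $\eps\to0$.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{rigidity}
If $m_\lambda(o)=m_\lambda^K$, then $(M,g)$ is isometric to $M_K$.
\end{proposition}

\begin{proof}
Now $\mu=\eps$, and we let $\eps\to0$. Let $\Omega_0$ be the component of $\{G>U_*\}\cup\{o\}$ containing $o$. On compact subsets of $\Omega_0\setminus\{o\}$ the functions $\rho$ converge smoothly to $U^{-1}(G)$, which we again call $\rho$.

Choose a smooth solution $\xi$ of $(D^2+\Lambda^2)\xi=0$ near $o$ with $\langle\xi(o),\psi_0\rangle\neq0$. Testing \eqref{source} against a cutoff of $\xi$ shows that the $L^2$ norm of $\psi_1$ on a fixed small annulus is bounded below uniformly in $\eps$. Let $V\Subset\Omega_0\setminus\{o\}$ be any smooth connected domain containing this annulus, and rescale $(\alpha,\beta)$ to have norm one in $L^2(V)$. By \eqref{massineq} and the lower bound, $\caT_i\to0$ and $E_i\to0$ in $L^2(V)$.

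In terms of $\alpha$ and $\beta$, the definitions and \eqref{system} read
\begin{align*}
\caT_1&=\sqrt{w_1}\,(\nabla\alpha+\sigma_1d\rho\otimes\alpha)^\circ,&D\alpha&=2\sigma_1\nabla\rho\cdot\alpha-\tau_1E_1,\\
\caT_2&=\sqrt{w_2}\,(\nabla\beta+\sigma_2d\rho\otimes\beta)^\circ,&D\beta&=2\sigma_2\nabla\rho\cdot\beta+\tau_2E_2.
\end{align*}
Hence $(\alpha,\beta)$ is bounded in $H^1(V)$, and a subsequence converges in $L^2(V)$ to a nonzero limit. The limit satisfies $E_1=E_2=0$ and, for all tangent vectors $e$,
\begin{align*}
\nabla_e\alpha=-\sigma_1\big(d\rho(e)\alpha+e\cdot\nabla\rho\cdot\alpha\big),\qquad\nabla_e\beta=-\sigma_2\big(d\rho(e)\beta+e\cdot\nabla\rho\cdot\beta\big).
\end{align*}
So $\alpha$ and $\beta$ are smooth and have constant length. The equations $\beta=\nabla\rho\cdot\alpha$ and $\alpha=-\nabla\rho\cdot\beta$ then show that neither vanishes and that $|\nabla\rho|=1$. Differentiating the first of them in a direction $e\perp\nabla\rho$ gives $\sigma_2e\cdot\alpha=(\nabla_e\nabla\rho)\cdot\alpha-\sigma_1e\cdot\alpha$. Since $V$ was arbitrary, we conclude that
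\begin{align*}
|\nabla\rho|=1,\qquad\nabla^2\rho=\frac CS(g-d\rho^2)\qquad\text{on }\Omega_0\setminus\{o\}.
\end{align*}

The integral curves of $\nabla\rho$ are therefore unit speed geodesics. By completeness they are defined for $0<\rho<\rho_*$. They issue from $o$, because $\rho$ is bounded below away from $o$. Hence $\exp_o$ is a diffeomorphism from the ball of radius $\rho_*$ onto $\Omega_0$, and integrating the Hessian equation gives $g=d\rho^2+S^2g_{\Sp^2}$ there.

If $K\leq0$, then $\Omega_0=M$ and we are done. If $K=1$, the level sets of $\rho$ shrink to a single point $o'$ as $\rho\to\pi$. Since $M\setminus\{o'\}$ is connected, it equals $\Omega_0$. So $M$ has constant curvature one and volume $2\pi^2$, and it is the unit sphere.
\end{proof}

\subsection{The range of the spectral parameter}

\begin{proposition}\label{range}
Let $K=1$. The inequality \eqref{main} holds for $\lambda=3/4$ whenever $R\geq6$. For every $\lambda\in(0,3/4)$ it fails on the product of $\R$ with the two-sphere of radius $1/\sqrt3$, which has $R=6$.
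\end{proposition}

\begin{proof}
The first claim follows from Proposition \ref{massprop} and the continuity of \eqref{massheat} in $\lambda$.

At $\lambda=3/4$ the masses of the sphere and of the cylinder both vanish. Indeed, the Green function of the cylinder is then $\sqrt3\,(2\cosh\sqrt3t-2\cos\vartheta)^{-1/2}$, where $t$ is the height and $\vartheta$ the angle. Put $z=1-4\lambda/3\in(0,1)$. Expanding in spherical harmonics, we find
\begin{align*}
m_\lambda^{1}&=\frac2\pi\sum_{l\geq1}l^2\Big(\frac1{l^2-\frac14-\frac34z}-\frac1{l^2-\frac14}\Big),\\
m_\lambda^{\rm cyl}&=\sqrt3\sum_{l\geq0}\Big[\Big(1-\frac z{(2l+1)^2}\Big)^{-1/2}-1\Big].
\end{align*}
We compare the Taylor coefficients in $z$. The linear ones are $3\pi/8>1.17$ for the sphere and $\sqrt3\pi^2/16<1.07$ for the cylinder. Every higher coefficient of $m_\lambda^1$ is at least $8/(3\pi)>0.84$, which is the contribution of $l=1$. The coefficients of $m^{\rm cyl}_\lambda$ decrease, and the quadratic one is $\sqrt3\pi^4/256<0.66$. Hence $m^{\rm cyl}_\lambda<m^1_\lambda$.
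\end{proof}

\section{Determinants}\label{dets}

Let $M$ be closed and $\lambda>0$. By definition $\log\det(-\Delta+\lambda)=-\zeta'(0)$, where $\zeta$ is the analytic continuation of
\begin{align*}
\zeta(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-\lambda t}\int_Mp_t(x,x)\,dv(x)\,dt.
\end{align*}
Let $p_t^K$ be the diagonal value of the heat kernel of $M_K$. Define $d_K(\lambda)$ in the same way, with the integral over $M$ replaced by $p_t^K$. For $K>0$ this is the logarithm of the determinant on $M_K$ divided by the volume. For $K\leq0$ we have $p_t^K=(4\pi t)^{-3/2}e^{Kt}$, which gives $d_K(\lambda)=-(\lambda-K)^{3/2}/(6\pi)$.

\begin{proof}[Proof of Corollary \ref{detcor}]
Suppose that $R\equiv6K$ and put $\Theta(t)=\int_M(p_t(x,x)-p_t^K)\,dv$. The first two heat coefficients cancel, so $\Theta(t)=O(t^{1/2})$ as $t\to0$. Also $\Theta$ is bounded for large $t$. By Fubini's theorem and \eqref{massheat},
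\begin{align*}
\log\det(-\Delta+\lambda)-d_K(\lambda)\Vol(M)&=-\int_0^\infty e^{-\lambda t}\Theta(t)\frac{dt}t\\
&=-\frac1{4\pi}\int_\lambda^\infty\!\!\int_M\big(m_s(x)-m_s^K\big)\,dv(x)\,ds.
\end{align*}
Parts (a) and (b) now follow from Theorem \ref{mainthm}.

For (c), recall that in odd dimensions the determinant of an invertible conformal Laplacian is a conformal invariant \cite{PR}. By the solution of the Yamabe problem \cite{LP}, we may thus assume that $g$ attains the Yamabe constant and has $R\equiv6$. Then $\caL_g=-\Delta+\frac34$ and $\Vol(M)/\Vol(\Sp^3)=(\caY(M,[g])/\caY(\Sp^3))^{3/2}$. So (c) is the case $K=1$, $\lambda=\frac34$ of (b).
\end{proof}

\section{Prospects: Singular spaces and other parameters}\label{prospects}

By \eqref{massheat} and Theorem \ref{mainthm}, a complete three-manifold has $R\geq6K$ exactly when
\begin{align*}
\int_0^\infty e^{-\lambda t}\big(p_t(x,x)-p_t^K\big)\,dt\geq0\qquad\text{for all }x\text{ and all }\lambda>\max(0,3K/4).
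\end{align*}
This condition involves no derivatives of the metric. It would be interesting to know whether it leads to a useful notion of a lower scalar curvature bound for singular spaces, and under which kinds of convergence it is preserved.

Two other questions are left open. For $K<0$ one may ask whether \eqref{main} extends to negative $\lambda$ on manifolds where the Green function still exists. Our reduction to bounded $\ell$ uses the sign of $\lambda$. In dimensions four and higher the singularity of the Green function depends on the curvature, and we do not know what the correct comparison statement is.

\section{Appendix}

We refer to \cite{LM} for spinors. Clifford multiplication satisfies $e\cdot e\cdot\phi=-|e|^2\phi$. It is skew-symmetric for $\langle\cdot,\cdot\rangle$, the real part of the Hermitian product. In an orthonormal frame the Dirac operator is $D=\sum_ae_a\cdot\nabla_{e_a}$, and the Lichnerowicz formula states that $D^2=\nabla^*\nabla+R/4$.

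On a complete manifold, compactly supported smooth spinors are dense in $\{\phi\in L^2:D\phi\in L^2\}$ for the graph norm \cite[Theorem II.5.7]{LM}. If $R\geq6K$, the Lichnerowicz formula therefore gives, for all such $\phi$,
\begin{align}\label{H1}
\|\nabla\phi\|_2^2\leq\|D\phi\|_2^2+\tfrac32|K|\,\|\phi\|_2^2.
\end{align}

We write $f=O_j(r^a)$ if $|\nabla^if|=O(r^{a-i})$ for $0\leq i\leq j$. Let $\nabla^*\nabla+E$ be an operator of Laplace type with smooth coefficients on a three-manifold, acting on functions or on spinors. Suppose that $(\nabla^*\nabla+E)f=4\pi f_0\delta_o$ near $o$. Hadamard's parametrix (see \cite[Section 17.4]{Hor}; the construction for bundles is the same) gives
\begin{align}\label{hadamard}
f=r^{-1}f_0+f_1+O_2(r),
\end{align}
where $f_0,f_1$ are elements of the fibre at $o$, extended by radial parallel transport.

For a spinor-valued one-form $T$ we put $\tr T=\sum_ae_a\cdot T(e_a)$ and $T^\circ(e)=T(e)+\frac13e\cdot\tr T$. Then $|T|^2=|T^\circ|^2+\frac13|\tr T|^2$. The vector fields $Y$ and $Z$ are defined by
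\begin{align}\label{YZ}
\langle Y(\phi),e\rangle=\langle\nabla_e\phi+e\cdot D\phi,\phi\rangle,\qquad\langle Z(\phi_1,\phi_2),e\rangle=\langle e\cdot\phi_1,\phi_2\rangle.
\end{align}
For a real function $f$ we have $Y(f\phi)=f^2Y(\phi)$. By the Lichnerowicz formula and the product rule,
\begin{align}\label{divYZ}
\begin{aligned}
\dv Y(\phi)&=|\nabla\phi|^2-|D\phi|^2+\tfrac14R|\phi|^2,\\
\dv Z(\phi_1,\phi_2)&=\langle D\phi_1,\phi_2\rangle-\langle\phi_1,D\phi_2\rangle.
\end{aligned}
\end{align}

\begin{lemma}\label{weighted}
For $\phi\in H^2_{\rm loc}$ and a locally Lipschitz vector field $V$, almost everywhere
\begin{align*}
\dv\big(Y(\phi)+|\phi|^2V\big)&=\big|(\nabla\phi+V^\flat\otimes\phi)^\circ\big|^2-\tfrac23\big|D\phi-\tfrac12V\cdot\phi\big|^2\\
&\quad+\big(\tfrac14R+\dv V-\tfrac12|V|^2\big)|\phi|^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $T=\nabla\phi+V^\flat\otimes\phi$, so that $\tr T=D\phi+V\cdot\phi$. By \eqref{divYZ} the left-hand side equals
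\begin{align*}
|T|^2-|D\phi|^2+\big(\tfrac14R+\dv V-|V|^2\big)|\phi|^2.
\end{align*}
It remains to insert $|T|^2=|T^\circ|^2+\frac13|\tr T|^2$ and to note that
\begin{align*}
\tfrac13|D\phi+V\cdot\phi|^2-|D\phi|^2=-\tfrac23|D\phi-\tfrac12V\cdot\phi|^2+\tfrac12|V|^2|\phi|^2.
\end{align*}
\end{proof}

\end{document}
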